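\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\bR{\mathbb{R}}
\newcommand\cB{\mathcal{B}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cP{\mathcal{P}}
\newcommand\cS{\mathcal{S}}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[SPDEs with measurable coefficients]
{On the Krylov--Safonov theorem for nondivergence form SPDEs with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the H\"older estimate and the Harnack inequality, in all moments, for nondivergence form parabolic SPDEs with gradient noise and merely measurable second order coefficients $a$. If $a$ is nonrandom, the noise coefficients $\sigma$ may be random and merely measurable. If $a$ is random, it suffices that $\sigma$ be Lipschitz continuous in the space variable, and both estimates fail under every weaker modulus of continuity.
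\end{abstract}

\maketitle

\section{Introduction}

We work on a probability space $(\Omega,\cF,P)$ with a complete right continuous filtration $\{\cF_t\}$, its predictable $\sigma$-field $\cP$, and independent $\cF_t$-Wiener processes $w^1,w^2,\dots$. Our subject is the interior regularity of solutions of
\begin{equation}\label{eq}
du_t=(L_tu_t+b^i_tD_iu_t)\,dt+\sigma^{ik}_tD_iu_t\,dw^k_t,
\qquad L_t=a^{ij}_t(x)D_{ij},
\end{equation}
where $x\in\bR^d$, $d\ge1$, and repeated indices are summed. The coefficients are bounded functions of $(\omega,t,x)$, and the matrix $2a-\sigma\sigma^*$ is uniformly positive definite.

For $\sigma=0$ the theorem of Krylov and Safonov \cite{KS} provides a H\"older estimate and a Harnack inequality which require no regularity of $a$. It is the basis of the theory of fully nonlinear equations. The noise in \eqref{eq} scales like $L$, so it is not a lower order perturbation, and the existing theory of \eqref{eq} asks for much more. For instance, the $W^2_p$-theory in \cite{Kr99} assumes that $a$ is uniformly continuous and $\sigma$ is Lipschitz continuous in $x$. For divergence form equations Krylov \cite{Kr09,KrH} relaxed the continuity of $a$ to a VMO condition, while $\sigma$ still had to have small oscillation in the uniform norm. These papers lead to two questions. How much of the deterministic theory of equations with discontinuous coefficients survives gradient noise? Is any regularity of $\sigma$ really needed?

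The earlier results known to us on H\"older and Harnack estimates with measurable $a$ concern the divergence form. Without gradient noise, H\"older continuity is proved in \cite{KNP,HWW}, and a Harnack inequality in probability in \cite{Wa}. For measurable $\sigma$, Dareiotis and Gerencs\'er \cite{DG} obtained a weak Harnack inequality and almost sure continuity at each fixed point. Agresti, Sauerbrey, and Veraar \cite{ASV} used stochastic characteristics to prove H\"older continuity for $\sigma\in C^{3+\varepsilon}$. Their exponent is random and there are no moment bounds. They list rough noise, a nonrandom exponent, and moment bounds as open problems.

Here we treat the nondivergence form. We prove that for every $p>0$
$$
E[u]_{\theta,Q_1}^p\le NE\big(\osc_{Q_2}u\big)^p
\quad\text{and, if $u\ge0$,}\quad
E\max_{Q^-}u^p\le NE\min_{Q_1}u^p ,
$$
where the cylinders are the usual ones and the H\"older exponent $\theta$ is nonrandom. This holds for measurable $a$ in each of two cases:

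(A) $a$ is nonrandom, and $\sigma$ is random and merely measurable;

(B) $a$ is random, and $\sigma$ is random and Lipschitz continuous in $x$.

\noindent
The parabolicity condition is the usual one and does not depend on $p$. The two cases cannot be merged. If $a$ is random and $\sigma$ is only required to have some modulus of continuity weaker than the Lipschitz one, both estimates fail, even for $a$ uniformly close to the unit matrix and $\sigma$ uniformly close to zero.

In case (A) there is no stochastic flow, and one cannot integrate by parts. We apply It\^o's formula with the fundamental solution of $\partial_t-L$ as a weight. Such weights are familiar in the deterministic theory \cite{FS,Es}. This gives energy estimates, on which we run a stochastic De Giorgi iteration (cf.\ \cite{HWW,DG}). The role of the Sobolev inequality is played by Duhamel's formula and the deterministic Harnack inequality. The idea of gaining integrability from a fundamental solution is used in \cite{PP} for ultraparabolic equations. Lower bounds come from the observation that, for small $q>0$, the function $1/Eu^{-q}$ is essentially a supersolution of the \emph{deterministic} equation.

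In case (B) we remove the noise by a change of variables. Instead of the flow of $\sigma$, which is not smooth enough, we use coordinates which solve an auxiliary parabolic SPDE. This is in the spirit of Zvonkin's transformation \cite{Zv}.

In both cases we arrive at the same three estimates in probability. A good-$\lambda$ inequality of the kind introduced in \cite{BG} turns them into a decay of high moments of the oscillation, fast enough to be summed over all small cylinders.

\section{Main results}\label{sec main}

By $B_r(x)$ we denote the closed ball of radius $r$ centered at $x$, and $B_r=B_r(0)$. Set
$$
Q_r(t,x)=[t-r^2,t]\times B_r(x),\quad Q_r=Q_r(4,0),\quad \Pi_R=[0,4]\times B_R .
$$
Thus $Q_2=[0,4]\times B_2$ and $Q_1=[3,4]\times B_1$. Also let $Q^-=[1,2]\times B_1$ and
$$
[u]_{\theta,Q}=\sup_{(t,x)\ne(s,y)\in Q}
\frac{|u_t(x)-u_s(y)|}{(|x-y|+|t-s|^{1/2})^\theta}.
$$
If $\tau$ is a stopping time, we write $Q^\tau=Q\cap\{t<\tau\}$. Over the empty set, oscillations, seminorms, and suprema of nonnegative functions are zero. The symbol $|\cdot|$ stands for Euclidean and $\ell_2$ norms.

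For a cylinder $Q$, let $\cS(Q)$ be the set of adapted random functions $v$, continuous on $Q$, such that
$$
dv_t=F_t\,dt+G^k_t\,dw^k_t
$$
in the sense of distributions in $x$, where $F$ and $G$ are $\cP\times\cB(\bR^d)$-measurable and
$$
|D^2v|,\ F,\ |G|^2\in L_{d+1}(Q)\quad\text{(a.s.)}.
$$
We call $F$ the drift of $v$. By the Gagliardo--Nirenberg inequality, $|Dv|^2\in L_{d+1}(Q)$ (a.s.) as well. Mollifying in $x$, one sees that $\cS(Q)$ is stable under composition with $C^2$ functions and multiplication by smooth functions, and that It\^o's formula holds for these operations. A \emph{solution in $Q$} is a function $u\in\cS(Q)$ satisfying \eqref{eq}.

Fix $\delta\in(0,1]$ and $K>0$. The following assumptions refer to the cylinder in which the equation is considered.

\begin{assumption}\label{as1}
The coefficients are $\cP\times\cB(\bR^d)$-measurable, $a$ is symmetric, and $|b|\le K$. With $\alpha^{ij}=\frac12\sigma^{ik}\sigma^{jk}$, for all $\xi\in\bR^d$ we have
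$$
a^{ij}\xi^i\xi^j\le\delta^{-1}|\xi|^2,\qquad
(a^{ij}-\alpha^{ij})\xi^i\xi^j\ge\delta|\xi|^2 .
$$
\end{assumption}

\begin{assumption}\label{as2}
At least one of the following holds:

(A) $a$ does not depend on $\omega$;

(B) $|\sigma_t(x)-\sigma_t(y)|\le K|x-y|$ for all $\omega,t,x,y$.
\end{assumption}

\begin{theorem}\label{thm holder}
There is $p_0=p_0(d,\delta)>1$ with the following property. Let Assumptions \ref{as1} and \ref{as2} hold, $p\in(0,\infty)$, and $\theta=1/(p\vee p_0)$. Then every solution $u$ in $Q_2$ satisfies
\begin{equation}\label{holder}
E[u]_{\theta,Q_1}^p\le NE\big(\osc_{Q_2}u\big)^p,\qquad N=N(d,\delta,K,p).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm harnack}
Let Assumptions \ref{as1} and \ref{as2} hold and $p\in(0,\infty)$. Then every nonnegative solution $u$ in $Q_2$ satisfies
\begin{equation}\label{harnack}
E\max_{Q^-}u^p\le NE\min_{Q_1}u^p,\qquad N=N(d,\delta,K,p).
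\end{equation}
\end{theorem}

The expectations in \eqref{harnack} cannot be dropped. Indeed, $\exp(x^1+w^1_t+t/2)$ solves $du=\Delta u\,dt+D_1u\,dw^1_t$, and the ratio of its values at two different times is an unbounded random variable.

The next result shows that Assumption \ref{as2} is sharp.

\begin{theorem}\label{thm example}
Let $\varpi\geq0$ be a nondecreasing function on $[0,\infty)$ such that $\varpi(r)/r\to\infty$ as $r\downarrow0$. There is a sequence of equations \eqref{eq}, with $b=0$, one Wiener process, and predictable coefficients $a^{(n)}$, $\sigma^{(n)}$, and there are solutions $u^{(n)}$ of these equations in $Q_2$, such that

(i) $a^{(n)}$ tends to the unit matrix and $\sigma^{(n)}\to0$, uniformly in $(\omega,t,x)$;

(ii) $|\sigma^{(n)}_t(x)-\sigma^{(n)}_t(y)|\le\varpi(|x-y|)$;

(iii) $0\le u^{(n)}\le2$, and $u^{(n)}_t(x)\to1+\operatorname{sign}x^1$ uniformly in $(\omega,t)$ whenever $x^1\ne0$.

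\noindent
In particular, neither \eqref{holder} nor \eqref{harnack} holds for this sequence with any $p,\theta,N>0$ independent of $n$.
\end{theorem}

Lower order and free terms can be added.

\begin{corollary}\label{cor}
Let Assumptions \ref{as1} and \ref{as2} hold. Let $c,f$ be real-valued and $\nu,g$ be $\ell_2$-valued $\cP\times\cB(\bR^d)$-measurable functions with $|c|,|\nu|\le K$ and $|f|,|g|\le M$, where $M>0$ is a constant. If $a$ is random, assume also that $\nu$ and $g$ are Lipschitz continuous in $x$ with constants $K$ and $M$. Let $u\in\cS(Q_2)$, $|D^2u|\in L_{d+3}(Q_2)$ (a.s.), and
$$
du=(Lu+b^iD_iu+cu+f)\,dt+(\sigma^{ik}D_iu+\nu^ku+g^k)\,dw^k_t .
$$
Then for each $p>0$ there are $\theta=\theta(d,\delta,p)>0$ and $N=N(d,\delta,K,p)$ such that
$$
E[u]^p_{\theta,Q_1}\le N\big(E\max_{Q_2}|u|^p+M^p\big).
$$
If $f=g=0$ and $u\ge0$, then \eqref{harnack} holds.
\end{corollary}

\begin{remark}
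Since $a$ may be random in case (B), the theorems apply to fully nonlinear equations
$$
du=\Phi_t(x,D^2u)\,dt+\sigma^{ik}_t(x)D_iu\,dw^k_t
$$
with Lipschitz $\sigma$, provided that $\Phi_t(x,0)=0$ and the derivative of $\Phi$ in its matrix argument satisfies the conditions imposed on $a$. Case (A) covers nonlinear noise,
$$
du=a^{ij}_t(x)D_{ij}u\,dt+G^k_t(x,u,Du)\,dw^k_t,
\qquad \tfrac12|G_t(x,u,\xi)|^2\le(1-\delta)a^{ij}_t(x)\xi^i\xi^j,
$$
with nonrandom uniformly elliptic $a$ and no continuity of $G$. Here one takes $\sigma^{ik}=G^k(aDu)^i/(aDu,Du)$, and $\sigma=0$ where $Du=0$.
\end{remark}

\begin{remark}
Like the estimates in \cite{KS}, ours are a priori estimates. In particular, they hold uniformly along smooth approximations of the coefficients which respect the assumptions. We do not claim solvability in $\cS$ for measurable coefficients, which may fail even for $\sigma=0$. We also do not treat unbounded free terms.
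\end{remark}

Theorems \ref{thm holder} and \ref{thm harnack} will be derived from the following statement, which describes the equation after a dilation.

\begin{theorem}\label{thm three}
For every $n\ge1$ there is $R_0=R_0(d,\delta,n)\ge20$, and for every $R\ge R_0$ there is $\eta=\eta(d,\delta,n,R)\in(0,1)$, such that the following holds. Let Assumptions \ref{as1} and \ref{as2} be satisfied with $K=R^{-2}$. Let $u$ be a solution in $\Pi_R$, and let $\gamma\le\tau\le4$ be stopping times.

(i) Let $\ell$ be $\cF_\gamma$-measurable. Suppose that on $\{\gamma<\tau\}$ we have $u_\gamma\le\ell$ in $B_R$ and $u\le\ell+1$ in $[\gamma,\tau]\times B_R$. Then
$$
P\big(u>\ell+1/4\text{ somewhere in }Q_1^\tau\cap\{t>\gamma\}\big)\le R^{-n}P(\gamma<\tau).
$$

(ii) If $0\le u\le1$ in $\Pi_R^\tau$, then
$$
P\big(\osc_{Q_1^\tau}u>1-\eta\big)\le R^{-n}P(\tau>0).
$$

(iii) If $u\ge0$ in $\Pi_R$, then
$$
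P\big(\min_{Q_1}u<\eta\min_{B_{1/2}}u_0\mid\cF_0\big)\le R^{-n}\quad\text{(a.s.)}.
$$
\end{theorem}

\begin{remark}\label{rem cond}
The hypotheses are preserved if we condition $P$ on an event from $\cF_0$, and solutions can be multiplied by $\cF_0$-measurable factors. Hence in (ii) we may assume that $\tau>0$ (a.s.). In (iii) we may assume that $\min_{B_{1/2}}u_0=1$ and estimate only the unconditional probability.
\end{remark}

We use two deterministic results. Let $V\in W^{1,2}_{d+1}(Q)\cap C(Q)$, where $Q=[0,T]\times B_\rho$ and $T\le5$. Let $\bar a$ be measurable and symmetric with eigenvalues in $[\delta/4,4/\delta]$, and set $\bar L=\bar a^{ij}D_{ij}+\bar b^iD_i$.

\smallskip
(D1) \emph{Maximum principle} \cite{Tso,Kr86}. If $\|\bar b\|_{L_{d+1}(Q)}\le1$ and $\partial_tV\le\bar LV+f$, then $V$ exceeds its maximum over the parabolic boundary by at most $N(d,\delta,\rho)\|f\|_{L_{d+1}(Q)}$.

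\smallskip
(D2) \emph{Harnack inequality} (\cite{KS}; for unbounded $\bar b$ see \cite{KST}). Let $p>d+2$, $\|\bar b\|_{L_p(Q)}\le1$, $V\ge0$, and $\partial_tV=\bar LV$. Then $V_s(x)\le N(d,\delta,p,\rho,\varepsilon)V_t(y)$ whenever $x,y\in B_{\rho/2}$, $0<\varepsilon\le s\le t-\varepsilon$, and $t\le T$.

\smallskip
Theorem \ref{thm three} is proved in Section \ref{sec A} in case (A) and in Section \ref{sec B} in case (B). The remaining proofs are in Section \ref{sec proofs}.

\section{Auxiliary results for equations with nonrandom $a$}\label{sec A}

In this section $R\ge3$, Assumption \ref{as1} holds in $\Pi_R$ with $K=1$, and $a$ is nonrandom. The constants $N$ depend only on $d$ and $\delta$. Set
$$
C_j=[3-2^{-j},4]\times B_{1+2^{-j}},\qquad j=0,1,\dots
$$

We first construct a fundamental solution of $\partial_t-L$. Extend $a$ outside $\Pi_R$ as the unit matrix. Let $L^l$, $l=1,2,\dots$, be operators whose coefficients are mollifications of $a$ converging to $a$ almost everywhere. For $0\le s\le t\le5$, let $T^l_{s,t}\varphi(x)$ be the value at $(t,x)$ of the bounded solution of $\partial_tY=L^lY$, $Y_s=\varphi$. These operators are given by probability kernels. By the maximum principle, for $\varphi\in C_0^\infty$,
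\begin{equation}\label{mom}
\int|y-x|^2\,T^l_{s,t}(x,dy)\le\frac{2d}{\delta}(t-s),\qquad
|T^l_{s,t}\varphi-\varphi|\le N(t-s)\sup|D^2\varphi| .
\end{equation}
The first bound gives tightness. The second one and the H\"older estimate of \cite{KS} show that the functions $T^l_{s,t}\varphi(x)$ are equicontinuous in $(s,t,x)$. Hence, along a subsequence, $T^l_{s,t}\varphi(x)\to T_{s,t}\varphi(x)$ locally uniformly for every bounded continuous $\varphi$. The $T_{s,t}$ are probability kernels, weakly continuous in $(s,t,x)$, the operator $T_{t,t}$ is the identity, and $T_{r,t}=T_{s,t}T_{r,s}$. Krylov's estimate (\cite{Kr80}, Section 2.3)
\begin{equation}\label{krylov}
\int_0^tT^l_{r,t}|h_r|(x)\,dr\le N\|h\|_{L_{d+1}(\bR^{d+1})}
\end{equation}
passes to $T$ for continuous compactly supported $h$, and therefore holds for $T$ and all Borel $h$.

Put $t_0=\delta/(16d)$ and define probability measures on $\bR^d$ by
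$$
m_s=T_{s,5}(0,\cdot),\qquad \mu=T_{0,t_0}(0,\cdot).
$$
Then $m_t(T_{s,t}\varphi)=m_s(\varphi)$, and \eqref{mom} gives $\mu(B_{1/2})\ge1/2$.

\begin{lemma}\label{lem kernel}
(i) There is $\kappa=\kappa(d,\delta)>0$ such that for $(t,x)\in C_0$, $0\le s<t$, and Borel $\varphi\ge0$
\begin{equation}\label{ultra}
T_{s,t}\varphi(x)\le N(t-s)^{-\kappa}m_s(\varphi),\qquad
\mu(\varphi)\le NT_{0,t}\varphi(x).
\end{equation}
For $s\in[2,4)$ the measure $m_s$ charges every nonempty open subset of $B_1$.

(ii) Let $z\in\cS(\Pi_R)$ vanish in a fixed neighborhood of $\{|x|=R\}$, and let $dz=F\,dt+G^k\,dw^k_t$. Extend $z,F,G$ by zero, and fix $(t,x)\in[0,5]\times\bR^d$. Then (a.s.) for all $s\le t\wedge4$
\begin{equation}\label{duhamel}
T_{s,t}z_s(x)=T_{0,t}z_0(x)+\int_0^sT_{r,t}(F_r-L_rz_r)(x)\,dr
+\int_0^sT_{r,t}G^k_r(x)\,dw^k_r .
\end{equation}
\end{lemma}

\begin{proof}
(i) It suffices to prove \eqref{ultra} for $T^l$ and smooth $\varphi$. The second inequality is (D2). By (D2) and scaling,
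$$
T^l_{s,s+h}\varphi(x)\le NT^l_{s,s+2h}\varphi(x).
$$
Start with $h=t-s$ and double it until $h\ge1/4$. Then $s+h\le9/2$, and one more application of (D2) leads to the point $(5,0)$. This proves the first inequality. The last assertion follows from it, because $T_{s,t}\varphi(x)>0$ if $\varphi\geq0$ is continuous, $\varphi(x)>0$, and $t$ is close to $s$.

(ii) Let $z^\varepsilon,F^\varepsilon,G^\varepsilon$ be the mollifications in $x$. For them, and with $T^l,L^l$ in place of $T,L$, formula \eqref{duhamel} follows from It\^o's formula and the identity $\partial_rT^l_{r,t}\varphi=-T^l_{r,t}L^l_r\varphi$.

Let $l\to\infty$. By \eqref{krylov} and the density of continuous compactly supported functions,
$$
\int_0^sT^l_{r,t}h^l_r(x)\,dr\to\int_0^sT_{r,t}h_r(x)\,dr
\quad\text{if } h^l\to h \text{ in } L_{d+1}.
$$
This applies (a.s.) to $h^l=F^\varepsilon-L^lz^\varepsilon$. Since $G^\varepsilon$ is continuous in $x$, the stochastic integrands converge in $L_2([0,t\wedge4],\ell_2)$ (a.s.) by dominated convergence. Finally let $\varepsilon\to0$, applying \eqref{krylov} to $F^\varepsilon-F$, $L(z^\varepsilon-z)$, and $|G^\varepsilon-G|^2$.
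\end{proof}

Call $v\in\cS(\Pi_R)$ a \emph{subsolution} if $v\ge0$ and
$$
dv=F\,dt+\sigma^{ik}D_iv\,dw^k_t\quad\text{with}\quad F\le Lv+b^iD_iv .
$$
If $u$ is a solution and $\Phi\in C^2$, the drift of $v=\Phi(u)$ is
\begin{equation}\label{chain}
Lv+b^iD_iv-\Phi''(u)(a^{ij}-\alpha^{ij})D_iuD_ju .
\end{equation}
So a nonnegative convex $C^2$ function of a solution is a subsolution. The same is true of a nonnegative nondecreasing convex $C^2$ function of a subsolution.

\begin{lemma}\label{lem energy}
Let $v$ be a subsolution. Let $\zeta\ge0$ be a smooth nonrandom function on $\Pi_R$ which vanishes near $\{|x|=R\}$, and let $\zeta_0v_0=0$. Then for $t\le5$, $x\in\bR^d$, and any stopping time $\tau\le t\wedge4$
$$
E\,T_{\tau,t}(\zeta_\tau^2v_\tau^2)(x)
+\delta E\int_0^\tau T_{r,t}(\zeta_r^2|Dv_r|^2)(x)\,dr
\le E\int_0^\tau T_{r,t}(\Theta_rv_r^2)(x)\,dr,
$$
where $\Theta=\big[2\zeta\partial_t\zeta+N(\zeta^2+|D\zeta|^2+\zeta|D^2\zeta|)\big]_+$.
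\end{lemma}

\begin{proof}
The drift $F$ of $z=\zeta^2v^2$ satisfies
\begin{align*}
F-Lz&\le v^2(\partial_t-L)\zeta^2-8\zeta va^{ij}D_i\zeta D_jv
+2\zeta^2v|Dv|-2\delta\zeta^2|Dv|^2\\
&\le\Theta v^2-\delta\zeta^2|Dv|^2 .
\end{align*}
Insert this in \eqref{duhamel}, localize the stochastic integral, and use Fatou's lemma.
\end{proof}

The following local maximum principle turns a bound on $Ev^2$ at each point into a bound on the supremum of $v$.

\begin{lemma}\label{lem max}
For any subsolution $v$, stopping time $\tau\le4$, and $\lambda>0$,
$$
P\big(\sup_{Q_1^\tau}v>\lambda\big)\le N\lambda^{-2}\sup_{(t,x)\in C_0}E\,v_t^2(x)I_{t<\tau}.
$$
\end{lemma}

\begin{proof}
We may take $\lambda=1$. Let $c_j=1-2^{-j}$. By mollifying the lower bound below, we find smooth nondecreasing convex functions $\Phi_j$ with
$$
(y-c_j-2^{-j-2})_+\le\Phi_j(y)\le(y-c_j)_+ .
$$
The subsolutions $v^{(j)}=\Phi_j(v)$ satisfy
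\begin{equation}\label{levels}
(v-1)_+\le v^{(j+1)}\le(v^{(j)}-2^{-j-2})_+ .
\end{equation}
With numbers $\lambda_j>0$ to be chosen, set $\tau_0=\tau$ and
$$
U_j(t)=\int_0^tm_r\big(|v_r^{(j)}|^2I_{C_j}(r,\cdot)\big)\,dr,\qquad
\tau_{j+1}=\tau_j\wedge\inf\{t:U_j(t)\ge\lambda_j\}.
$$
Let $A_j=EU_j(\tau_j)$. Then $A_0$ is at most twice the supremum in the statement.

Fix $j$. Take a smooth $\zeta$ such that $0\le\zeta\le1$, $\zeta=1$ on $C_{j+1}$, $\zeta=0$ in $\Pi_R\setminus C_j$, and $|\partial_t\zeta|+|D\zeta|^2+|D^2\zeta|\le N4^j$. Write $z=\zeta^2v^{(j)}$ and $dz=F\,dt+G^k\,dw^k_t$. Then
$$
F-Lz\le f,\quad |G|\le f,\qquad f:=N4^j\big(v^{(j)}I_{C_j}+\zeta|Dv^{(j)}|\big).
$$
Lemma \ref{lem energy} with $(t,x)=(5,0)$ gives
\begin{equation}\label{fbound}
E\int_0^{\tau_j}m_r(f_r^2)\,dr\le N64^jA_j .
\end{equation}

Let $h\in(0,1]$, $(t,x)\in C_{j+1}$, and $s\in[t-2h,t-h]$. By \eqref{duhamel}, on the event $\{t<\tau_{j+1}\}$ we have (a.s.)
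\begin{equation}\label{split}
v_t^{(j)}(x)\le T_{s,t}z_s(x)+J_s,
\end{equation}
where
$$
J_s=\int_s^tI_{r\le\tau_j}T_{r,t}f_r(x)\,dr+\int_s^tI_{r\le\tau_j}T_{r,t}G^k_r(x)\,dw^k_r .
$$
On the same event $U_j(t)\le\lambda_j$. Hence Jensen's inequality and \eqref{ultra} yield
$$
\Big(\frac1h\int_{t-2h}^{t-h}T_{s,t}z_s(x)\,ds\Big)^2\le N_1h^{-\kappa-1}\lambda_j .
$$
We define $\lambda_j=N_1^{-1}h^{\kappa+1}4^{-j-2}$ and average \eqref{split} in $s$. In view of \eqref{levels},
$$
v_t^{(j+1)}(x)I_{t<\tau_{j+1}}\le\frac1h\int_{t-2h}^{t-h}|J_s|\,ds .
$$
By the It\^o isometry and Jensen's inequality,
$$
E|v_t^{(j+1)}(x)|^2I_{t<\tau_{j+1}}\le4E\int_{t-2h}^tI_{r\le\tau_j}T_{r,t}(f_r^2)(x)\,dr .
$$
Integrate this over $C_{j+1}$ against $m_t(dx)\,dt$, and use $m_t(T_{r,t}\varphi)=m_r(\varphi)$ and \eqref{fbound}. We get
$$
A_{j+1}\le N_2h64^jA_j,
$$
where $N_2\ge1$ is independent of $h$ and $j$.

Now choose $h=N_2^{-1}128^{-j}$. Then $A_j\le2^{-j(j-1)/2}A_0$, whereas $\lambda_j$ tends to zero only geometrically. Therefore
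$$
P(\tau_{j+1}<\tau_j\text{ for some }j)\le\sum_jA_j/\lambda_j\le NA_0 .
$$
Outside this event $U_j(\tau)\le\lambda_j\to0$. By \eqref{levels}, $v\le1$ in $Q_1^\tau$ almost everywhere with respect to $m_t(dx)\,dt$. Since $v$ is continuous, Lemma \ref{lem kernel} (i) shows that $v\le1$ everywhere in $Q_1^\tau$.
\end{proof}

Next comes the lower bound.

\begin{lemma}\label{lem growth}
Let $q=\delta^2/3$. There is $R_1=R_1(d,\delta)$ such that the following holds for $R\ge R_1$. Let $u$ be a solution in $\Pi_R$, let $\tau$ be a stopping time with $0<\tau\le4$, and let $u\ge0$ in $\Pi_R^\tau$. Suppose that $u_0\ge1$ on a nonrandom closed set $\Gamma\subset B_{1/2}$ with $\mu(\Gamma)\ge1/4$. Then for all $\varepsilon>0$
$$
P(u<\varepsilon\text{ somewhere in }Q_1^\tau)\le N\varepsilon^q .
$$
\end{lemma}

\begin{proof}
By localization we may assume that the $L_{d+1}(\Pi_R^\tau)$-norms of $|D^2u|$ and $|Du|^2$ are bounded by a constant. Let $\Psi\ge0$ be a convex $C^2$ function on $\bR$ which equals $(y+\varepsilon)^{-q/2}$ for $y\ge0$. Set $v=\Psi^2(u)$. For $t\le\tau$ we have $v=(u+\varepsilon)^{-q}\le\varepsilon^{-q}$, and by \eqref{chain} the drift of $v$ is at most
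$$
Lv+|Dv|-\frac{\delta}{q}\frac{|Dv|^2}{v}\le Lv+v-\frac2\delta\frac{|Dv|^2}{v}.
$$

Introduce the nonrandom function
$$
V_t(x)=1+E\,v_t(x)I_{t<\tau},
$$
with $V_t=1$ for $t\ge4$. It is bounded and right continuous in $t$ with values in $C(B_R)$. Also $|D^2V|,|DV|^2\in L_{d+1}(\Pi_R)$. By the Cauchy--Schwarz inequality,
$$
|DV_t|^2\le V_t\,E\big(v_t^{-1}|Dv_t|^2I_{t<\tau}\big).
$$
We have $v_tI_{t<\tau}=v_{t\wedge\tau}-v_\tau I_{\tau\le t}$, and $v_\tau I_{\tau\le t}$ is nondecreasing in $t$. As $a$ is nonrandom, $L$ commutes with expectation. It follows that for $s\le t$ and almost all $x$
$$
V_t-V_s\le\int_s^t\Big(L_rV_r+V_r-\frac2\delta\frac{|DV_r|^2}{V_r}\Big)\,dr .
$$
The averages $V^h_t=h^{-1}\int_t^{t+h}V_s\,ds$ belong to $W^{1,2}_{d+1}(\Pi_R)\cap C(\Pi_R)$ and satisfy
$$
\partial_tV^h\le LV^h+V^h-\frac2\delta\frac{|DV^h|^2}{V^h}+f^h,
$$
where $f^h\to0$ in $L_{d+1}(\Pi_R)$ as $h\downarrow0$. Hence for $H^h=e^t/V^h$ we obtain
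$$
(\partial_t-L)H^h=e^t\Big(\frac1{V^h}-\frac{(\partial_t-L)V^h}{(V^h)^2}
-\frac{2a^{ij}D_iV^hD_jV^h}{(V^h)^3}\Big)\ge-e^4|f^h| .
$$

Further, $H_0^h\to1/V_0$ uniformly, and $V_0\le2$ on $\Gamma$. So there is a smooth $\varphi$ supported in $B_1$ such that $0\le\varphi\le1/3$, $\varphi=1/3$ on $\Gamma$, and $\varphi\le H^h_0$ for all small $h$. The function
$$
Y^l_t(x)=T^l_{0,t}\varphi(x)-R^{-2}(|x|^2+2d\delta^{-1}t)
$$
satisfies $(\partial_t-L^l)Y^l\le0$, and $Y^l\le H^h$ on the parabolic boundary of $\Pi_R$. By (D1),
$$
Y^l-H^h\le N(d,\delta,R)\big(\|f^h\|_{L_{d+1}(\Pi_R)}+\|(L^l-L)H^h\|_{L_{d+1}(\Pi_R)}\big).
$$
Let $l\to\infty$ and then $h\downarrow0$. Using \eqref{ultra}, we find that on $C_0$
$$
e^t/V_t\ge T_{0,t}\varphi-NR^{-2}\ge N^{-1}\mu(\Gamma)-NR^{-2}.
$$
Thus $V\le N$ on $C_0$ if $R_1$ is large. It remains to apply Lemma \ref{lem max} to the subsolution $\Psi(u)$ with $\lambda=(2\varepsilon)^{-q/2}$.
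\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm three} in case (A)]
(i) Take a smooth convex $\Phi$ with $(y-1/8)_+\le\Phi(y)\le y_+$, and set
$$
v_t=I_{\gamma<\tau}I_{t>\gamma}\Phi(u_t-\ell).
$$
Since $\Phi(u_\gamma-\ell)=0$ on $\{\gamma<\tau\}$, this is a subsolution. Moreover, $v_0=0$ and $v_t\le I_{\gamma<\tau}$ for $t\le\tau$. Let
$$
\zeta_t(x)=\chi(x)\exp\big(-N't-\sqrt{1+|x|^2}\big),
$$
where $\chi$ is a cut-off function which equals $1$ on $B_{R-1}$, vanishes near $\{|x|=R\}$, and has two derivatives bounded by $N$. If $N'=N'(d,\delta)$ is large, then $\Theta=0$ for $|x|\le R-1$ and $\Theta\le Ne^{-2R}$ everywhere. Lemma \ref{lem energy} with the stopping time $t\wedge\tau$ gives
$$
E\,v_t^2(x)I_{t<\tau}\le Ne^{-2R}P(\gamma<\tau),\qquad(t,x)\in C_0 .
$$
For large $R_0$, assertion (i) now follows from Lemma \ref{lem max} with $\lambda=1/8$.

(ii) Assume that $\tau>0$. Since $C(B_{1/2})$ is separable, $\Omega$ splits into countably many events from $\cF_0$, on each of which $|u_0-\psi|\le1/4$ in $B_{1/2}$ for some nonrandom continuous $\psi$. We condition on one of them. One of the sets $\{\psi\ge1/2\}$, $\{\psi\le1/2\}$ has $\mu$-measure at least $1/4$. Accordingly, Lemma \ref{lem growth} applies to $4u$ or to $4(1-u)$. If the oscillation in (ii) exceeds $1-\eta$, each of $u$ and $1-u$ takes a value below $\eta$ in $Q_1^\tau$. The probability of this is at most $N(4\eta)^q$, which is less than $R^{-n}$ for small $\eta$.

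(iii) Use Remark \ref{rem cond} and Lemma \ref{lem growth} with $\Gamma=B_{1/2}$ and $\tau=4$.
\end{proof}

\section{Auxiliary results for equations with Lipschitz $\sigma$}\label{sec B}

In this section $n,u,\gamma,\tau$ are as in Theorem \ref{thm three}, and condition (B) holds with $K=R^{-2}$. We fix $p=2(n+d+1)$ and allow the constants $N$ to depend on $d,\delta,n$.

We need the following special case of Theorems 5.1 and 7.2 of \cite{Kr99}. Let $\hat\sigma$ be predictable and Lipschitz continuous on $\bR^d$ with constant at most $1$, and let $\frac12\hat\sigma^{ik}\hat\sigma^{jk}\xi^i\xi^j\le(\delta^{-1}-\delta)|\xi|^2$. Then, for predictable $g$, the problem
\begin{equation}\label{aux}
dz=\delta^{-1}\Delta z\,dt+(\hat\sigma^{ik}D_iz+g^k)\,dw^k_t,\qquad z_0=0,
\end{equation}
has a unique $W^2_p$-solution, which is continuous in $t$ with values in $C^1(\bR^d)$, and
\begin{equation}\label{Lp}
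E\sup_{t\le4}\|z_t\|^p_{C^1}+E\int_0^4\|z_t\|^p_{W^2_p}\,dt
\le NE\int_0^4\|g_t\|^p_{W^1_p(\ell_2)}\,dt,
\end{equation}
provided that the right-hand side is finite.

\begin{lemma}\label{lem change}
Let $R$ be large enough, depending on $d,\delta,n$. There are random maps $\phi_t:\bR^d\to\bR^d$, continuous in $(t,x)$, and an event $\Omega'$ with
$$
P(\Omega\setminus\Omega')\le R^{-n}P(\gamma<\tau),
$$
such that the following holds almost surely on $\Omega'\cap\{\gamma<\tau\}$.

(i) Each $\phi_t$ is a $C^1$ diffeomorphism, $\phi_\gamma(x)=x$, and $|\phi_t(x)-x|\le R/8$.

(ii) In $Q=[\gamma,\tau]\times B_{R/2}$ the function $V_t=u_t\circ\phi_t^{-1}$ belongs to $W^{1,2}_{d+1}\cap C$ and satisfies
\begin{equation}\label{pde}
\partial_tV=\bar a^{lm}D_{lm}V+\bar b^lD_lV,
\end{equation}
where $\bar a$ has eigenvalues in $[\delta/4,4/\delta]$ and $\|\bar b\|_{L_p(Q)}\le NR^{-1/2}$.
\end{lemma}

\begin{proof}
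Take a smooth $\chi$ supported in the interior of $B_1$, with $0\le\chi\le1$ and $\chi=1$ on $B_{3/4}$. Put
$$
\sigma^0_t=I_{\gamma<t\le\tau}\sigma_t(0),\qquad
g_t(x)=I_{\gamma<t\le\tau}\chi(x/R)\big(\sigma_t(x)-\sigma_t(0)\big),\qquad
\hat\sigma=\sigma^0+g .
$$
Then $|g|\le R^{-1}$ and $|Dg|\le NR^{-2}$. For $\gamma<t\le\tau$ the matrix $\hat\sigma_t(x)$ is a convex combination of $\sigma_t(x)$ and $\sigma_t(0)$. Thus $\hat\sigma$ is admissible in \eqref{aux} for large $R$. Let $z^l$, $l=1,\dots,d$, solve \eqref{aux} with free term $(g^{lk})_k$, and define
$$
\xi^l_t=\int_0^t(\sigma^0_s)^{lk}\,dw^k_s,\qquad \phi_t(x)=x+\xi_t+z_t(x).
$$
Both $\xi$ and $z$ vanish for $t\le\gamma$. For $\gamma<t\le\tau$ and $x\in B_{3R/4}$,
\begin{equation}\label{phi}
d\phi^l=\delta^{-1}\Delta\phi^l\,dt+\sigma^{ik}D_i\phi^l\,dw^k_t .
\end{equation}

Let $\Omega'$ be the event on which
$$
\sup_{[0,4]\times\bR^d}(|z|+|Dz|)+\|D^2z\|_{L_p([0,4]\times\bR^d)}\le R^{-1/2},
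\qquad\sup_{t\le4}|\xi_t|\le R/16 .
$$
The right-hand side of \eqref{Lp} is at most $NR^{d-p}P(\gamma<\tau)$, and $E\sup_t|\xi_t|^p\le NP(\gamma<\tau)$. Hence, for large $R$,
$$
P(\Omega\setminus\Omega')\le N(R^{d-p/2}+R^{-p})P(\gamma<\tau)\le R^{-n}P(\gamma<\tau).
$$
Let $\tau'$ be the first time when $\sup_x(|z_t|+|Dz_t|)\ge1/2$ or $|\xi_t|\ge R/10$. Up to that time (i) holds if $R\ge20$. On $\Omega'$ that time is not reached, which proves (i).

To derive \eqref{pde} we work in $\Sigma=[\gamma,\tau\wedge\tau']\times B_{2R/3}$. Write \eqref{eq} and \eqref{phi} as
$$
du=F\,dt+G^k\,dw^k_t,\qquad d\phi^l=H^l\,dt+S^{lk}\,dw^k_t ,
$$
and denote mollifications in $x$ by the subscript $\varepsilon$. The maps $\phi_\varepsilon=x+\xi+z_\varepsilon$ are smooth diffeomorphisms obeying the same bounds as $\phi$. By the implicit function theorem and It\^o's formula, $W=u_\varepsilon\circ\phi_\varepsilon^{-1}$ has a differential $dW=\hat F\,dt+\hat G^k\,dw^k_t$ whose coefficients are smooth in the space variable. We apply the It\^o--Wentzell formula to $u_\varepsilon=W\circ\phi_\varepsilon$ and compare the differentials. This gives
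\begin{align*}
\hat G^k&=G^k_\varepsilon-S^{lk}_\varepsilon D_lW,\\
\hat F&=F_\varepsilon-H^l_\varepsilon D_lW
-\tfrac12S^{lk}_\varepsilon S^{mk}_\varepsilon D_{lm}W-S^{lk}_\varepsilon D_l\hat G^k .
\end{align*}
Here $\hat F$, $\hat G$, and the derivatives of $W$ and $\hat G$ are evaluated at $\phi_\varepsilon(x)$, and everything else at $x$.

Recall that $\sigma$ is Lipschitz continuous and $p\ge2d+2$. Hence, as $\varepsilon\to0$, almost surely in $\Sigma$:
\begin{itemize}
\item $u_\varepsilon$, $\phi_\varepsilon$, $D\phi_\varepsilon$, and $S_\varepsilon$ converge uniformly;
\item $Du_\varepsilon$, $D^2\phi_\varepsilon$, $H_\varepsilon$, and $DS_\varepsilon$ converge in $L_{2d+2}$;
\item $D^2u_\varepsilon$, $F_\varepsilon$, $G_\varepsilon$, and $DG_\varepsilon$ converge in $L_{d+1}$.
\end{itemize}
The vector $(DW)\circ\phi_\varepsilon$ is found from $D_iu_\varepsilon=D_i\phi^l_\varepsilon\,(D_lW)\circ\phi_\varepsilon$. It therefore converges to $(DV)\circ\phi$ in $L_{2d+2}$, and its gradient converges in $L_{d+1}$. In particular, $|D^2V|\in L_{d+1}$. Since $u$ and $\phi$ have the same noise coefficients,
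$$
G^k-S^{lk}(D_lV)\circ\phi=\sigma^{ik}\big(D_iu-D_i\phi^l\,(D_lV)\circ\phi\big)=0 .
$$
Consequently $\hat G\circ\phi_\varepsilon$ and its gradient tend to zero in $L_{d+1}$, and $\hat F\circ\phi_\varepsilon$ tends in $L_{d+1}$ to
$$
F-H^l(D_lV)\circ\phi-\tfrac12S^{lk}S^{mk}(D_{lm}V)\circ\phi .
$$
We test the equation for $W$ with smooth functions supported inside $B_{R/2}$, change variables, and let $\varepsilon\to0$. The stochastic integral disappears. After expressing $F$ through $V$ by the chain rule, we obtain \eqref{pde} with
$$
\bar a^{lm}\circ\phi=(a^{ij}-\alpha^{ij})D_i\phi^lD_j\phi^m,\qquad
\bar b^l\circ\phi=(L-\delta^{-1}\Delta)z^l+b^iD_i\phi^l .
$$
The bounds on $\bar a$ follow from $|Dz|\le1/2$. On $\Omega'$ we have
$$
\|\bar b\|_{L_p(Q)}\le NR^{-1/2}+NR^{-2+d/p}\le NR^{-1/2}.\qedhere
$$
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm three} in case (B)]
We use Remark \ref{rem cond}, take $\gamma=0$ in (ii) and (iii), and take $\tau=4$ in (iii). It suffices to show that the events in question do not occur on $\Omega'\cap\{\gamma<\tau\}$.

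Suppose that $W$ solves \eqref{pde} in $[\gamma,\tau]\times B_\rho(y_0)\subset Q$, and that $W\le1$ and $W_\gamma\le0$ there. Apply (D1) to $W-\rho^{-2}(|y-y_0|^2+8d\delta^{-1}t)$. For $R$ large, depending also on $\rho$, this gives
\begin{equation}\label{barrier}
W_t(y_0)\le8d\delta^{-1}\rho^{-2}t+N(d,\delta,n,\rho)R^{-1/2}.
\end{equation}
Note also that $\phi_t(B_1)\subset B_{R/4}$.

(i) Take $W=V-\ell$, $\rho^2=256d/\delta$, and $y_0\in B_{R/4}$. For large $R$ the right-hand side of \eqref{barrier} is at most $1/4$.

(ii) We may assume that $\tau>3$. Let $t_1=\delta/(128d)$. One of the nonnegative solutions $V$ and $1-V$ is at least $1/2$ at $(t_1,0)$. By (D2) it is at least $\eta=\eta(d,\delta,n,R)>0$ in $[3,\tau]\times B_{R/4}$.

(iii) Apply \eqref{barrier} to $W=1-V$ with $\rho=1/2$ and $y_0=0$. For large $R$ we get $V_{t_1}(0)\ge1/2$. Then (D2) gives $V\ge\eta$ in $[3,4]\times B_{R/4}$.
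\end{proof}

\section{Proof of Theorems \ref{thm holder}, \ref{thm harnack}, and \ref{thm example}}\label{sec proofs}

The oscillation of a solution over a cylinder is not known at the initial time, so one cannot normalize by it as in the deterministic proof. The next lemma gets around this.

\begin{lemma}\label{lem decay}
There are $R\ge20$ and $p_0>1$, depending only on $d$ and $\delta$, with the following property. Let Assumptions \ref{as1} and \ref{as2} hold with $K=R^{-2}$. Then for any solution $u$ in $\Pi_R$, stopping time $\tau\le4$, and $p\ge p_0$,
$$
E\big(\osc_{Q_1^\tau}u\big)^p\le R^{-d-4}E\big(\osc_{\Pi_R^\tau}u\big)^p .
$$
\end{lemma}

\begin{proof}
Take $n=3(d+5)$, and let $R=R_0$ and $\eta$ be given by Theorem \ref{thm three}. Denote the oscillations on the left and on the right by $Y$ and $X$. We claim that for $\lambda>0$ and $0<\beta\le\eta/3$
\begin{equation}\label{good}
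P\big(Y>\lambda,\ X<(1+\beta)\lambda\big)\le3R^{-n}P\big(X\ge(1-\beta)\lambda\big).
\end{equation}

The oscillation $O_t$ of $u$ over $[0,t]\times B_R$ is a continuous nondecreasing adapted process. Set
$$
\gamma=\tau\wedge\inf\{t:O_t\ge(1-\beta)\lambda\},\qquad
\tau'=\tau\wedge\inf\{t:O_t\ge(1+\beta)\lambda\}.
$$
Let $\cE$ be the event on the left of \eqref{good}. On $\cE$ we have $\gamma<\tau'=\tau$, and on $\{\gamma<\tau'\}$ we have $X\ge(1-\beta)\lambda$. Let $M^+$ and $M^-$ be the maximum and minimum of $u$ over $[0,\gamma]\times B_R$. On $\{\gamma<\tau'\}$ we have $M^+-M^-\ge(1-\beta)\lambda$, and for $t\le\tau'$
\begin{equation}\label{range}
M^--2\beta\lambda\le M^+-(1+\beta)\lambda\le u_t\le M^-+(1+\beta)\lambda\le M^++2\beta\lambda .
\end{equation}

First consider $A=\{0=\gamma<\tau'\}\in\cF_0$. By \eqref{range}, Theorem \ref{thm three} (ii) applies with the stopping time $\tau'I_A$ to the solution
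$$
\frac{u-\max_{B_R}u_0+(1+\beta)\lambda}{(1+3\beta)\lambda}.
$$
On $\cE\cap A$ its oscillation over $Q_1^\tau$ exceeds $(1+3\beta)^{-1}\ge1-\eta$. Hence
$$
P(\cE,\gamma=0)\le R^{-n}P(\gamma<\tau').
$$

On $\cE\cap\{\gamma>0\}$ continuity gives $M^+-M^-=(1-\beta)\lambda$. Since $Y>\lambda$, at some point of $Q_1^\tau$ either $u>M^++\beta\lambda/2$ or $u<M^--\beta\lambda/2$. Necessarily $t>\gamma$ at this point. By \eqref{range}, Theorem \ref{thm three} (i) applies to $\pm u/(2\beta\lambda)$, with $\ell=\pm M^\pm/(2\beta\lambda)$ and the stopping times $\gamma,\tau'$. Hence
$$
P(\cE,\gamma>0)\le2R^{-n}P(\gamma<\tau'),
$$
and \eqref{good} follows.

Multiply \eqref{good} by $p\lambda^{p-1}$ and integrate. Since $(1-\beta)^{-1}\le(1+\beta)^2$, we get
$$
EY^p\le\big[(1+\beta)^{-p}+3R^{-n}(1+\beta)^{2p}\big]EX^p .
$$
Define $p_0$ by $(1+\eta/3)^{p_0}=R^{d+5}$. For $p\ge p_0$ we can choose $\beta\le\eta/3$ with $(1+\beta)^p=R^{d+5}$. The bracket then equals $4R^{-d-5}\le R^{-d-4}$.
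\end{proof}

In the next two lemmas and in the proofs of Theorems \ref{thm holder} and \ref{thm harnack}, $u$ is a solution in $Q_2$, Assumptions \ref{as1} and \ref{as2} hold, and $N=N(d,\delta,K,p)$. We may assume that $K\ge1$.

We will use dilations. The function $u_{s+r^2t}(y+rx)$ solves an equation of the form \eqref{eq} relative to the filtration $\{\cF_{s+r^2t}\}$ and the Wiener processes $r^{-1}(w^k_{s+r^2t}-w^k_s)$. Its coefficients satisfy our assumptions with the same $\delta$ and with $Kr$ in place of $K$. Thus Theorem \ref{thm three} and Lemma \ref{lem decay} apply in any cylinder $[s,s+4r^2]\times B_{Rr}(y)\subset Q_2$ with
$$
r\le r_0:=(KR^2)^{-1}.
$$

\begin{lemma}\label{lem holder}
Let $p>0$ and $\theta=1/(p\vee p_0)$. Let $Q=Q_\rho(z_0)$ and $\tilde Q=Q_{\rho+h}(z_0)\subset Q_2$, where $h\in(0,1]$. Then for any stopping time $\tau\le4$
$$
E[u]^p_{\theta,Q^\tau}\le Nh^{-d-4}E\big(\osc_{\tilde Q^\tau}u\big)^p .
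$$
\end{lemma}

\begin{proof}
Denote the last oscillation by $X$, and first let $p\ge p_0$. If $z\in Q$, then $Q_h(z)\subset\tilde Q$. For $r\le r_0\wedge(h/R)$, Lemma \ref{lem decay} gives
$$
E\big(\osc_{Q_r^\tau(z)}u\big)^p\le R^{-d-4}E\big(\osc_{Q_{Rr}^\tau(z)}u\big)^p .
$$
By iteration, for $r\le r_0h$,
\begin{equation}\label{small}
E\big(\osc_{Q_r(z)\cap Q^\tau}u\big)^p\le N(r/h)^{d+4}EX^p .
\end{equation}
For $r>r_0h$ this inequality is trivial.

Let $r_j=2^{4-j}$, $j\ge1$. For each $j$ one can choose at most $Nr_j^{-d-2}$ points $z\in Q$ so that any two points of $Q$ at parabolic distance at most $r_j$ lie in one of the cylinders $Q_{2r_j}(z)$. Since $\theta p=1$, estimate \eqref{small} yields
$$
E[u]^p_{\theta,Q^\tau}\le N\sum_{j\geq1}r_j^{-1}r_j^{-d-2}(r_j/h)^{d+4}EX^p\le Nh^{-d-4}EX^p .
$$

For $p<p_0$ we use Lenglart's argument \cite{Le}. Let $Z=h^{(d+4)/p_0}[u]_{\theta,Q^\tau}$. Let $\tau_\lambda$ be the first time when the running oscillation of $u$ in $\tilde Q$ is at least $\lambda$. The case $p=p_0$, applied with $\tau\wedge\tau_\lambda$, shows that
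$$
P(Z>\lambda)\le P(X\ge\lambda)+N\lambda^{-p_0}E(X\wedge\lambda)^{p_0}.
$$
Multiplying by $p\lambda^{p-1}$ and integrating, we get $EZ^p\le NEX^p$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm holder}]
Take $z_0=(4,0)$, $\rho=h=1$, and $\tau=4$ in Lemma \ref{lem holder}, and use the continuity of $u$ at $t=4$.
\end{proof}

\begin{lemma}\label{lem spread}
Let $u\ge0$ and $p>0$. There is $\kappa_1=\kappa_1(d,\delta,K,p)$ such that for $t\in[0,2]$, $x\in B_{4/3}$, and $\varepsilon\in(0,1/2]$
$$
E\min_{B_\varepsilon(x)}u_t^p\le N\varepsilon^{-\kappa_1}E\min_{Q_1}u^p .
$$
\end{lemma}

\begin{proof}
We use Theorem \ref{thm three} with $n=2d+5$ and an $R\geq R_0$ to be chosen. Note that $r_0\le1/400$ and $Rr_0\le1/20$. For $r\le r_0$, $y\in B_{3/2}$, and $0\le s\le4-4r^2$, let $\cE_r(s,y)$ be the event that
$$
\min_{[s+3r^2,s+4r^2]\times B_r(y)}u<\eta\min_{B_{r/2}(y)}u_s .
$$
Its conditional probability given $\cF_s$ is at most $R^{-n}\le1/2$. In particular,
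$$
E\min_{B_{r/2}(x)}u_s^p\le2\eta^{-p}E\min_{B_r(x)}u^p_{s+4r^2}.
$$
We apply this with $r=2^{-j}r_0,\dots,r_0/2$, where $j\ge1$ is the least integer with $2^{-j-1}r_0\le\varepsilon$. This costs a factor $N\varepsilon^{-\kappa_1}$ and reduces the lemma to the case $\varepsilon=r_0/2$, $t\le5/2$.

Now let $r=r_0$. Consider the grid of points $(s,y)$ such that $s\in[t,4-4r^2]$, $4-s$ is an integer multiple of $r^2$, and $y$ belongs to an $r/8$-net of $B_{3/2}$ containing $x$. The net can be chosen so that the grid has at most $N(d)r^{-d-2}$ points. Let $\cE$ be the union of $\cE_r(t,x)$ and of the events $\cE_r(s,y)$ over the grid. Then
$$
P(\cE\mid\cF_t)\le N(d)(KR^2)^{d+2}R^{-2d-5}\le1/2
$$
if $R=R(d,\delta,K)$ is large.

Outside $\cE$, a lower bound for $u_s$ in $B_{r/2}(y)$ passes, with the factor $\eta$, to $u_{s'}$ in $B_{r/2}(y')$ whenever $s'-s\in[3r^2,4r^2]$ and $|y'-y|\le r/2$. The first such step takes us from $(t,x)$ to the grid. Every point of $Q_1$ lies in $[s+3r^2,s+4r^2]\times B_r(y)$ for a grid point $(s,y)$ with $s\ge3-4r^2$. Such a time $s$ is reached by steps of lengths $3r^2$ and $4r^2$. Their number is at least $1/(16r^2)\ge13/r$, which is enough to reach any point of the net. The total number of steps is at most $2r^{-2}$. Hence, outside $\cE$,
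$$
\min_{Q_1}u\ge\eta^{2/r^2}\min_{B_{r/2}(x)}u_t .
$$
The right-hand side is $\cF_t$-measurable, and the assertion follows.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm harnack}]
Let $J=E\min_{Q_1}u^p$, which we may assume to be finite. For $M>0$ and $\rho\in[1,4/3]$ set
$$
\tau=4\wedge\inf\{t:\max_{B_2}u_t\ge M\},\qquad
\Psi(\rho)=E\sup_{Q^\tau_\rho(2,0)}u^p\le M^p .
$$
Let $1\le\rho<\rho+2h\le4/3$ and $0<\varepsilon\le h$. Choose at most $N\varepsilon^{-d-2}$ points $(s,y)\in Q_\rho(2,0)$ such that the sets $[s,s+\varepsilon^2]\times B_\varepsilon(y)$ cover $Q_\rho(2,0)$. If $(t,x)\in Q^\tau_\rho(2,0)$ lies in such a set, then
$$
u_t(x)\le\min_{B_\varepsilon(y)}u_s+(3\varepsilon)^\theta[u]_{\theta,Q^\tau_{\rho+h}(2,0)}.
$$
By Lemmas \ref{lem spread} and \ref{lem holder},
$$
\Psi(\rho)\le N\varepsilon^{-\kappa_1-d-2}J+N\varepsilon^{\theta p}h^{-d-4}\Psi(\rho+2h).
$$
Take $\varepsilon$ to be a small constant multiple of $h^{(d+4)/(\theta p)}$. This is admissible because $\theta p\le1$. We obtain
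$$
\Psi(\rho)\le\tfrac12\Psi(\rho+2h)+Nh^{-\kappa_2}J,\qquad\kappa_2=\kappa_2(d,\delta,K,p).
$$
Iterate this along radii which increase from $1$ to $4/3$ with geometrically decreasing gaps, whose ratio $\vartheta<1$ satisfies $\vartheta^{\kappa_2}>1/2$. Since $\Psi$ is bounded, we get $\Psi(1)\le NJ$. Letting $M\to\infty$ gives \eqref{harnack}.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor}]
We add two space variables $y,z\in[-2,2]$ and set
$$
U_t(x,y,z)=e^{Ky}u_t(x)+Me^{2K}z .
$$
For any constant $A$, this function is a solution of \eqref{eq} in dimension $d+2$, with coefficients $\tilde a=\operatorname{diag}(a,A,A)$ and
$$
\tilde b=\big(b,\ c/K-AK,\ e^{K(y-2)}f/M\big),\qquad
\tilde\sigma=\big(\sigma,\ \nu/K,\ e^{K(y-2)}g/M\big).
$$
The last two rows of $\tilde\sigma$ have norm at most $1$. So for $\tilde\xi=(\xi,\xi')\in\bR^d\times\bR^2$
$$
\tfrac12|\tilde\sigma^*\tilde\xi|^2\le(1+\delta^2/2)\alpha^{ij}\xi^i\xi^j+N(\delta)|\xi'|^2 .
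$$
For large $A=A(\delta)$, Assumptions \ref{as1} and \ref{as2} therefore hold with a parabolicity constant depending only on $\delta$, and with $N(\delta,K)$ in place of $K$. Apply Theorem \ref{thm holder} to $U$ and set $y=z=0$. If $f=g=0$ and $u\geq0$, apply Theorem \ref{thm harnack} to $e^{Ky}u_t(x)$.
\end{proof}

The idea of the last proof is that the noise creates ripples whose second derivatives have the size of $D\sigma$. A random $a$ can follow their sign, and then it acts like a large drift.

\begin{proof}[\bf Proof of Theorem \ref{thm example}]
All functions will depend only on the first coordinate, which we denote by $x$, and we write $w=w^1$. Let $\chi$ be the odd $2$-periodic function equal to $y(y-1)/2$ on $[0,1]$. Then $\chi\in C^1$ and $|\chi|,|\chi'|\le1/2$, and we fix a version of $\chi''$ with values $\pm1$.

For $n\ge16$ choose $\varepsilon\in(0,n^{-3}]$ so that $2n^2r\le\varpi(r)$ for $r\le\varepsilon$. Define
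$$
y=\frac{x+\sqrt2\,w_t}{\varepsilon},\qquad
\psi=x+\varepsilon^2n^2\chi(y),\qquad s=\varepsilon n^2\chi'(y),\qquad v=\tanh(n\psi).
$$
Then $|s|\le1/n$, $D_1\psi=1+s$, and $D_{11}\psi=n^2\chi''(y)$. It\^o's formula, which is valid for $C^1$ functions with a bounded piecewise continuous second derivative, gives
$$
d\psi=n^2\chi''(y)\,dt+\sqrt2\,s\,dw_t .
$$
With $\rho=n(1-v^2)$ it follows that
$$
dv=\rho\big[n^2\chi''(y)-2nvs^2\big]\,dt+\sqrt2\,\rho s\,dw_t,
$$
$$
D_1v=\rho(1+s),\qquad D_{11}v=\rho\big[n^2\chi''(y)-2nv(1+s)^2\big].
$$
Hence $u^{(n)}=1+v$ is a solution of $du=a\Delta u\,dt+\sigma D_1u\,dw_t$ with the scalar predictable coefficients
$$
a=\frac{n^2\chi''(y)-2nvs^2}{n^2\chi''(y)-2nv(1+s)^2},\qquad
\sigma=\frac{\sqrt2\,s}{1+s}.
$$
Since $|\chi''|=1$ and $|v|\le1$, we have $|a-1|+|\sigma|\le N/n$ with an absolute constant $N$. This is (i). Next,
$$
|\sigma_t(x)-\sigma_t(x')|\le2n^2\big(|x-x'|\wedge\varepsilon\big)\le\varpi(|x-x'|),
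$$
which is (ii). Finally, $|\psi-x|\le n^{-4}$, and (iii) follows.
\end{proof}

\end{document}
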